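\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cs}{\mathbb{C}^{\times}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pn}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mN}{\mathcal{N}}
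\newcommand{\mR}{\mathcal{R}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Sec}{\op{Sec}}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\CT}{\op{CT}}
\newcommand{\Res}{\op{Res}}
\newcommand{\Ind}{\op{Ind}}
\newcommand{\str}{\op{str}}
\newcommand{\val}{\op{val}}
\newcommand{\ch}{\op{ch}}
\newcommand{\ev}{\op{ev}}
\newcommand{\ab}{\op{ab}}

\begin{document}

\title{A Verlinde Formula for Gromov-Witten Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the K-theoretic gauged Gromov-Witten invariants of $[X/G]$ on a smooth curve of any genus. Here $X$ is an arbitrary smooth projective variety and $G$ is a connected reductive group with torsion-free fundamental group. Above a level which is independent of the genus, the invariants are the correlation functions of a two-dimensional topological field theory. Its Frobenius algebra is obtained from the equivariant quantum K-ring of $X$ by imposing Bethe equations built from Seidel elements. When $X$ is a point, this is the index formula of Teleman and Woodward.
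\end{abstract}

This paper computes the gauged Gromov-Witten invariants of a quotient stack $[X/G]$ on a smooth curve $\Sigma$. They are indices of K-theory classes on the stack of principal $G$-bundles over $\Sigma$ equipped with a stable section of the associated $X$-bundle. All bundles are allowed, so the stack has infinite type. Our main theorem says that at large level these indices are the correlation functions of a topological field theory, and it builds that theory from genus zero invariants of $X$.

The invariants were proposed by Frenkel, Teleman \& Tolland \cite{FTT}, following \cite{Tseattle}. These authors constructed them for $[\op{pt}/\Cs]$, and predicted that they exist for other targets and form a topological field theory. For $X$ a point and $\Sigma$ smooth, the prediction is contained in the index formula of Teleman \& Woodward \cite{TW}, which extends Verlinde's. Halpern-Leistner \& Fernandez Herrero \cite{HLH} deduced from it a formula for linear representations $X$. In that case the sections form a derived vector bundle over the stack of bundles, and integrating over them produces tautological classes. When $X$ is projective, sections bubble, and the integral involves all rational curves in $X$. Invariants of projective $X$ defined with a stability condition were studied by Gonz\'alez \& Woodward \cite{GW}. As far as we know, neither a gluing law nor a formula in higher genus was available for general $X$.

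The shape of our answer has two sources. In physics, the twisted index of a three-dimensional gauge theory with linear matter is written as a sum over solutions of Bethe equations \cite{NS,BZ,CK}. In symplectic topology, Teleman \cite{Ticm} proposed that gauging is controlled by Seidel elements \cite{Sei}. This has been pursued in genus zero, for GIT quotients, by Pomerleano \& Teleman \cite{PT} and by Gonz\'alez \cite{Gon}.

We make no convexity, monotonicity or semisimplicity assumption on $X$, and no assumption on stabilizers. We do restrict ourselves to numerical invariants of smooth curves. The K-theory classes on $\Mbar_{g,n}$ which \cite{FTT} also asks for are not treated here.

\subsection{Sketch of the Construction}

We work over $\C$. As in \cite{TW}, $G$ is connected and reductive, and $\pi_1G$ is torsion-free. Let $T\subset B$ be a maximal torus and a Borel subgroup, $W$ the Weyl group, and $\Lambda\simeq\Z^r$ the cocharacter lattice. Characters of $T$ are written $t^\mu$, and $\partial_\lambda t^\mu=\mu(\lambda)t^\mu$. The roots of $B$ are positive, their sum is $2\rho$, and
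\[
\Delta_+=\prod_{\alpha>0}(1-t^\alpha),\qquad \delta=\prod_{\alpha>0}(1-t^\alpha)(1-t^{-\alpha}).
\]
Fix a representation $V_0$ of $G$ with finite kernel. Its trace form $h$ on $\Lambda$ defines a norm $|\lambda|$. A line bundle $\mL$ on $\Bun_G(\Sigma)$ has \emph{level} $q\in\mathbb{Q}$ if
\[
\mL=\det R\Gamma\big(\Sigma,P(V_0)\otimes K_\Sigma^{1/2}\big)^{-q}\quad\text{in }\op{Pic}\otimes\,\mathbb{Q}.
\]
Then $qh$ is integral, and so is the shifted form $k=qh+\sum_{\alpha>0}\alpha\otimes\alpha$.

Let $X$ be a smooth projective $G$-variety, and let $\omega$ be a positive real combination of ample equivariant line bundles. Let $\Sigma$ have genus $g$ and $n$ marked points. Write $\mathcal{M}_e$ for the stack of $G$-bundles $P\to\Sigma$ with a stable section $u$ of $P(X)$ such that $\deg u^*\omega=e$, and $\pi$ for its universal curve. (A generic $\omega$ separates all numerical degrees.) Fix algebraic classes $V_1,\dots,V_l\in K_G(X)$ and formal variables $s=(s_1,\dots,s_l)$. The \emph{gauged Gromov-Witten invariants} of algebraic classes $a_i\in K_G(X)$ are
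\begin{equation}\label{invariants}
\langle a_1,\dots,a_n\rangle_g=\sum_eQ^e\,\chi\Big(\mathcal{M}_e,\ \mO^{vir}\otimes\mL\otimes\exp\big({\textstyle\sum_j} s_jR\pi_*u^*V_j\big)\otimes{\textstyle\bigotimes_i}\ev_i^*a_i\Big).
\end{equation}

Now we describe the field theory. Let $\K$ be the Novikov field of complex series $\sum c_iQ^{e_i}$ with real exponents $e_i\to\infty$. Let $\mR$ be the ring of power series in $s$ whose coefficients are $\K$-analytic functions on a small neighborhood of the unit torus in $T$ (Section~\ref{coefficients}). The equivariant quantum K-ring of $X$, twisted by the $V_j$, is a Frobenius superalgebra
\[
\mA=K^*_T(X)\otimes_{R(T)}\mR,\qquad\text{with trace }\vartheta:\mA\to\mR.
\]
Sections of the $X$-bundle of degree $\lambda\in\Lambda$ over $\Pn^1$ define the \emph{Seidel element} $S_\lambda\in\mA^\times$. Put
\[
b_\lambda=(-1)^{2\rho(\lambda)}\,t^{-k(\lambda)}S_\lambda .
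\]
The \emph{Bethe equations} are $b_\lambda=1$. With $\CT$ denoting the constant term in $t$, define
\begin{align*}
A&=\mA/(b_\lambda-1:\lambda\in\Lambda), &\theta(a)&=\sum_{\lambda\in\Lambda}\CT\vartheta(ab_\lambda),\\
\mV&=A^W/\op{Ann}(\delta), &\theta_G(a)&=|W|^{-1}\theta(\delta a).
\end{align*}
The \emph{handle element} of a Frobenius superalgebra is the element whose pairing with $a$ is the supertrace $\str(a)$ of multiplication by $a$. We denote it by $H_A$ for $A$, and by $H$ for $\mV$.

\begin{maintheorem}
There is a number $q_0$, depending only on $G$, $X$, $\omega$ and $V_0$, such that the following hold at every level $q\ge q_0$, for all $g$ and $n$.
\begin{enumerate}
\item The complexes in \eqref{invariants} have finite-dimensional total cohomology, and the series lies in $\K[[s]]$.
\item $(\mV,\theta_G)$ is a Frobenius superalgebra, free of finite rank over $\K[[s]]$.
\item $\langle a_1,\dots,a_n\rangle_g=\theta_G(a_1\cdots a_nH^g)$.
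\end{enumerate}
\end{maintheorem}

The right side of (3) is the genus $g$ correlation function of the field theory defined by $\mV$. It obeys the gluing laws for both separating and non-separating circles. In the semisimple case it takes Verlinde's form.

\begin{maincorollary}
Suppose that, at $s=0$, the algebra $A$ is reduced and $\mA$ is \'etale over $\mR$ at the points of $\Spec A$. Near such a point $x$, the trace $\vartheta$ is multiplication by a function $\vartheta_x$. Then
\[
\langle a_1,\dots,a_n\rangle_g=\sum_x\left(\frac{\det(k-\partial\log S)}{\delta\,\vartheta_x}(x)\right)^{g-1}a_1(x)\cdots a_n(x),
\]
where $x$ runs over the $W$-orbits of solutions of the Bethe equations with $\delta(x)\ne0$.
\end{maincorollary}

The proof has four steps.
\begin{enumerate}
\item We integrate over the sections first, and bound the weights of the resulting complexes on $\Bun_G(\Sigma)$ linearly in the degree and in the instability of the bundle. The slopes do not depend on $g$ or $n$, which is why $q_0$ is uniform.
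\item For $T$-bundles, we reduce the integral over the Jacobian to genus one. There we degenerate the Jacobian to products of Losev-Manin spaces. The integral becomes the trace of $\mA$ over $\mR$ for a perturbed structure map, and a residue calculation identifies it with the trace of $A$.
\item We show that the index on the stack of parabolic $G$-bundles depends only on the restriction of a class to $T$-bundles. Two arguments of \cite{TW} then extend to our classes. Hecke modifications show that the index respects the Bethe equations, and on multiples of a high power of $\delta$ only $T$-bundles contribute.
\item It remains to exclude contributions from $\delta=0$. We show that they disappear after suitable classes are added to the list $V_j$, and then set the new variables to zero.
\end{enumerate}

\subsection{Plan of the Paper}

Section~\ref{sections} introduces the stack of sections and estimates weights.

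In Section~\ref{quantum}, we express integrals over sections of $T$-bundles through the quantum K-ring.

In Section~\ref{bethe}, we study the algebras $A$ and $\mV$.

In Section~\ref{jacobian}, we integrate over the Jacobian.

In Section~\ref{parabolic}, we analyze the index on the stack of parabolic bundles.

In Section~\ref{index}, we complete the proof and give examples. Section~\ref{further} says what is left open.

\section{The Stack of Sections}\label{sections}

We define the integral over stable sections for any family of curves and bundles, and then bound its weights.

\subsection{Definitions}

Let $(C,x_1,\dots,x_n)$ be a family of prestable curves over a smooth stack $S$, and let $P\to C$ be a $G$-bundle.

\begin{definition}
A \emph{stable section} consists of a prestable marked curve $(C',x'_i)$ of the same genus as $C$, a map $C'\to C$ which has degree one over each component and sends $x_i'$ to $x_i$, and a lift $u:C'\to P(X)$ which is a stable map. The stack of stable sections with $\deg u^*\omega=e$ is denoted $\varpi:\Sec_e\to S$.
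\end{definition}

This is a closed substack of a relative stack of stable maps, so $\varpi$ is proper and Deligne-Mumford. For $S=\Bun_G(\Sigma)$ it is $\mathcal{M}_e$.

Let $\mathfrak{C}$ be the stack of contractions $C'\to C$. After adding markings, every contraction is a stabilization. Hence $\mathfrak{C}$ is smooth, and it is flat over the stack $\mathfrak{M}$ of curves $C$ \cite{Beh}. The smoothing parameter of a node of $C$ pulls back to the product of the parameters of those nodes of $C'$ which lie on the chain joining its two branches.

We give $\Sec_e$ the structure of an open substack of the derived stack of sections over $\mathfrak{C}\times_{\mathfrak{M}}S$, with relative tangent complex $R\pi_*u^*T_X$. Then $\varpi$ is quasi-smooth, the structure sheaf represents $\mO^{vir}$, and $R\varpi_*$ preserves perfect complexes and commutes with base change; see \cite{MR,Khan}. Cohomology is always taken on the derived stack. We put
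\begin{equation}\label{defZ}
Z(C,P;a_1,\dots,a_n)=\sum_eQ^e\,R\varpi_*\Big(\exp\big({\textstyle\sum_j}s_jR\pi_*u^*V_j\big)\otimes{\textstyle\bigotimes_i}\ev_i^*a_i\Big).
\end{equation}
Thus \eqref{invariants} is the index of $\mL\otimes Z(a_1,\dots,a_n)$ over $\Bun_G(\Sigma)$.

\subsection{Weight Estimates}

The first lemma is a variant of the local cohomology estimates of \cite{Tquant}, which were extended to derived stacks in \cite{HL}.

\begin{lemma}\label{fixedweights}
Let $Y$ be a proper quasi-smooth derived Deligne-Mumford stack with a $\Cs$-action, whose coarse space embeds equivariantly in a projective space. Let $E$ be an equivariant perfect complex. Suppose that, at each fixed point $p$, the largest weight of $E_p$ plus the sum of the absolute values of the weights of the obstruction space $\op{Ob}_p$ is at most $N$. Then all weights of $R\Gamma(Y,E)$ are at most $N$.
\end{lemma}

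\begin{proof}
Stratify $Y$ by the preimages of the Bialynicki-Birula cells of the projective space. For one of the two directions of flow, each stratum is covered by invariant open sets $U$, with affine coarse space $\Spec R$, in which it is the zero set $U^-$ of all functions of positive weight. Intersections of these open sets have the same form. So it suffices to bound the weights of $R\Gamma_{U^-}(U,E)$.

This can be done \'etale locally on $\Spec R^{\Cs}$, near the image of a fixed point $p$. There the slice theorem \cite{AHR} presents $[U/\Cs]$ as the quotient of an affine scheme by the stabilizer $\Gamma$ of $p$, which is an extension of $\Cs$ by a finite group. Since $\Gamma$ is linearly reductive, the presentation lifts to the derived structure. For the same reason, after shrinking, the derived affine scheme is the zero locus of an equivariant map $U_1\to\op{Ob}_p$ with $U_1$ smooth and affine, and $E$ is an iterated extension of shifts of the $H^i(E_p)\otimes\mO$. Hence $R\Gamma_{U^-}(U,E)$ is a summand of an iterated extension of shifts of
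\[
H^i(E_p)\otimes\wedge^j\op{Ob}_p^\vee\otimes R\Gamma_{U_1^-}(U_1,\mO).
\]
Functions on the smooth variety $U_1^-$ have weights $\le0$, and its normal bundle is generated in negative weights. So the last factor has weights $\le0$.
\end{proof}

For a bundle $P$ on a smooth curve, let $\|P\|$ be the largest absolute value of a Harder-Narasimhan slope of $P(V_0)$. On a nodal curve, sum this over the components of the normalization. The slopes of any other associated vector bundle are bounded by a constant times $\|P\|$. A one-parameter group $\lambda:\Cs\to\op{Aut}(P)$ determines a conjugacy class of cocharacters, so it has a norm $|\lambda|$.

\begin{proposition}\label{weights}
There is a constant $c$, depending only on $G,X,\omega,V_0$, with the following property. Let $(C,P)$ be a single marked curve with a bundle, let $\lambda:\Cs\to\op{Aut}(P)$, and put $\bar e=e+c\|P\|$. Let $E$ be a tensor product of complexes $R\pi_*u^*V$, for $G$-equivariant bundles $V$, and complexes $\ev_i^*a_i$, where $a_i$ is a $\lambda$-equivariant perfect complex on $P_{x_i}(X)$ with weights $O(|\lambda|)$ at the fixed points.
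\begin{enumerate}
\item $\Sec_e$ is empty unless $\bar e\ge0$.
\item The weights of $\lambda$ on $R\Gamma(\Sec_e,E)$ have absolute value at most $(c\bar e+O(1))|\lambda|$.
\end{enumerate}
The term $O(1)$ depends on $E$, on the genus of $C$ and on its number of special points, but not on $P$, $\lambda$ or $e$.
\end{proposition}

\begin{proof}
We enlarge $c$ as needed. Let $L$ be a very ample equivariant line bundle. Since $u^*L$ is a quotient of $P(H^0(X,L))$, its negative degrees on the components of $C'$ add up to at least $-c\|P\|$. On a contracted component where $u$ is not constant, its degree is at least $1$.

Both $\omega$ and $c\omega-L$ are positive combinations of such line bundles. This gives (1), and we may assume $\|P\|\le\bar e$. It also shows that the absolute values of the degrees of $u^*L$ add up to at most $c\bar e$. In particular at most $c\bar e$ contracted components are non-constant, and by stability $C'$ has at most $c\bar e+O(1)$ nodes. Choose $L$ and a representation $V$ so that $T_X$ is a quotient of $V\otimes L^{-1}$. Passing to the normalization, we get
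\[
h^1(C',u^*T_X)\le h^1\big(C',P(V)\otimes u^*L^{-1}\big)\le c\bar e+O(1).
\]

Now let $u$ be fixed by $\lambda$, so that a finite cover of $\Cs$ acts on $C'$. Fixed points of $C'$ map to fixed points in the fibers of $P(X)$, where any given equivariant bundle $V$ has weights $O(|\lambda|)$. Applying Lemma~\ref{fixedweights} to the normalization of $C'$, for $\lambda$ and $\lambda^{-1}$, shows that $R\Gamma(C',u^*V)$ has weights $O(|\lambda|)$, with a constant depending only on $V$. Since $\mathfrak{C}$ is smooth and $\lambda$ acts trivially on $C$, the moving part of the obstruction space is a quotient of $H^1(C',u^*T_X)$. Lemma~\ref{fixedweights} now gives (2).
\end{proof}

The same bounds on degrees show that, over a base of finite type, only finitely many values of $e$ occur below any given number.

\section{Quantum K-Theory in the Presence of a Bundle}\label{quantum}

In this section $P$ is a $T$-bundle and $S$ is a smooth quasi-projective variety. The torus acts on $P$, and hence on $\Sec_e$ over $S$.

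\subsection{Coefficients}\label{coefficients}

Let $K_T^*(X)$ be topological equivariant K-theory. It has complex coefficients, as does $R(T)$, and signs follow the Koszul rule. The Bialynicki-Birula decomposition gives an algebraic correspondence which identifies $K_T^*(X)$ with $R(T)\otimes K^*(X^T)$. It follows that the K\"unneth formula holds and that the Poincar\'e pairing is perfect.

We extend \eqref{defZ} to $a_i\in K^*_T(X)$ by pushing forward to $P_{x_1}(X)\times_S\dots\times_SP_{x_n}(X)$ before passing to topological K-theory. After taking Chern characters, each coefficient of $Z$ lies in $R(T)\otimes H^*(S)$. If the $a_i$ correspond to classes on $X^T$, this coefficient is the pairing of those classes with a perfect complex on $S\times(X^T)^n$. Proposition~\ref{weights} applies to the fibers of that complex. So, for each monomial in $s$, the terms $Q^et^\mu$ of $Z$ satisfy
\begin{equation}\label{growth}
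|\mu|\le ce+O(1).
\end{equation}

The field $\K$ is complete and algebraically closed, with valuation $\val Q^e=e$. Choose a $W$-invariant rational polytope $\Pi\subset\Lambda\otimes\mathbb{R}$ which lies in $\{|y|<1/c\}$ and contains a ball $\{|y|\le\varepsilon_0\}$. Let $\mR_0$ be the ring of series $\sum c_\mu t^\mu$, $c_\mu\in\K$, with $\val c_\mu+\mu(y)\to\infty$ for all $y\in\Pi$. It is the affinoid algebra of the domain $\{\val t\in\Pi\}$; we use \cite{BGR} for such algebras. Put $\mR=\mR_0[[s]]$ and $\mA=K_T^*(X)\otimes_{R(T)}\mR$.

By \eqref{growth}, $Z$ takes values in $\mR\otimes H^*(S)$. It extends continuously to insertions from $\mA$, because
\begin{equation}\label{semilinear}
Z(\dots,t^\mu a_i,\dots)=t^\mu\ch P_{x_i}(\mu)\cdot Z(\dots,a_i,\dots),
\end{equation}
where $P(\mu)$ is the line bundle associated to $\mu$.

\subsection{Gluing}

Put $(a,a')_0=\chi(X,aa'\exp\sum s_jV_j)$. Let $\mathsf{F}(a,a')$ be the generating series of twisted two-point invariants, over the spaces $\Mbar_{0,2}(X,\beta)$ with $\beta\neq0$. The \emph{quantum pairing} is $(\,,)=(\,,)_0+\mathsf{F}$. By the string equation it equals $Z(\Pn^1;a,a',1)$ for the trivial bundle.

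The exponents of $Q$ in $\mathsf{F}$ are bounded below by a positive number. By \eqref{growth}, we may shrink $\Pi$ so that $\mathsf{F}$ is topologically nilpotent relative to $(\,,)_0$ at $s=0$. This fixes $\Pi$, independently of the $V_j$. The pairing then has an inverse $\eta\in\mA\otimes_\mR\mA$, given by a geometric series.

The next lemma is the family version of the axioms of Givental \cite{Giv} and Lee \cite{Lee}, and the proof is theirs.

\begin{lemma}\label{gluing}
\begin{enumerate}
\item A marked point with insertion $1$ may be forgotten.
\item Suppose that $C$ is obtained from a family $\widetilde C$ by gluing two sections. Then $Z(C,P;\dots)=Z(\widetilde C,P;\dots,\eta)$. If $\widetilde C$ is disconnected, $Z(\widetilde C)$ means the product over its components.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stack with one more marking $x$ is the derived fiber over $x$ of the universal map $C'\to C$. The direct image of $\mO_{C'}$ is $\mO_C$.

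(2) The locus in $\mathfrak{C}$ where the node persists has normal crossings. Its branches correspond to the nodes on the chain above it, so they are ordered. Its structure sheaf is resolved by those of the stacks on which $m+1$ of these nodes are chosen, for $m\ge0$. Pull this resolution back to $\Sec_e$. Cutting at the chosen nodes gives a stable section over $\widetilde C$ and $m$ non-constant two-pointed stable maps to the fiber over the node. Each cut node contributes the class of the diagonal times $\exp(-\sum s_jV_j)$, which is the inverse of $(\,,)_0$. The alternating sum over $m$ is the geometric series for $\eta$.
\end{proof}

\subsection{Seidel Elements}

Let $\mO(\lambda)$ be the $T$-bundle of degree $\lambda$ on $\Pn^1$. The quantum product, the trace and the Seidel elements are defined by
\[
(aa',a'')=Z(\Pn^1,\mO;a,a',a''),\qquad\vartheta(a)=(a,1),\qquad(S_\lambda,a)=Z(\Pn^1,\mO(\lambda);a).
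\]
From now on all products in $\mA$ are quantum products. Degenerating $\Pn^1$ to two components and applying Lemma~\ref{gluing} shows that the product is associative, and that
\[
Z(\Pn^1,\mO(\lambda);a_1,\dots,a_n)=\vartheta(S_\lambda a_1\cdots a_n),\qquad S_{\lambda+\lambda'}=S_\lambda S_{\lambda'},\qquad S_0=1 .
\]
All of this is $W$-equivariant, because the normalizer of $T$ acts on $X$.

Fix $x\in\Sigma$, and let $J=\op{Jac}(\Sigma)\otimes\Lambda$. For $d\in\Lambda$ we identify $\Bun^d_T(\Sigma)$ with $J\times BT$, by twisting with $\mO(-dx)$ and trivializing the universal bundle at $x$. Let
\[
\zeta:\mA\to\mR\otimes H^*(J)
\]
be the class $Z$ on $\Bun^0_T(\Sigma)$ with one insertion at $x$. It is $\mR$-linear, by \eqref{semilinear}.

\begin{lemma}\label{tails}
\begin{enumerate}
\item Suppose that $C$ has a tail $S\times\Pn^1$ with constant special points, carrying degree $\lambda$ and insertions $a_1,\dots,a_m$. Then $Z$ is unchanged if we erase the tail and insert $S_\lambda a_1\cdots a_m$ at the attaching point.
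\item If the tangent line at $x_1$ is trivial over $S$, then $Z(C,P(\lambda x_1);a,\dots)=Z(C,P;S_\lambda a,\dots)$.
\item On $\Bun_T^d(\Sigma)$ we have $Z(a_1,\dots,a_n)=\zeta(S_da_1\cdots a_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the bundle on the tail is $\mO(\lambda)$ twisted by its fiber at the node. The claim follows from Lemma~\ref{gluing} and \eqref{semilinear}. For (2), blow up $x_1\times0$ in $C\times\mathbb{A}^1$, and twist $P$ along the strict transform of $x_1\times\mathbb{A}^1$. The fiber over $0$ has a tail as in (1), and a cohomology class on $S\times\mathbb{A}^1$ has the same restriction to all fibers. For (3), use the same degeneration at $x$, and let all the marked points move onto the tail.
\end{proof}

\begin{remark}\label{potential}
Suppose that a twisting class $V_j$ is a virtual representation of $G$, with character $f$. Its index over $(\Pn^1,\mO(\lambda))$ is $f+\partial_\lambda f$. So the product does not depend on $s_j$, and $S_\lambda$ depends on $s_j$ only through the factor $\exp(s_j\partial_\lambda f)$.
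\end{remark}

\section{The Bethe Algebra}\label{bethe}

We show that $A$ and $\mV$ are Frobenius algebras, and we find a formula for the supertrace of $A$ which will be matched with geometry in Section~\ref{jacobian}. The Bethe equations are imposed one at a time.

\subsection{One Variable}

Let $\Bbbk$ be a connected affinoid $\K$-algebra, and let $R$ be the ring of functions on the annulus $|\val t|\le\varepsilon$ over $\Bbbk$. Let $\mC$ be a supercommutative $R$-algebra which is finite and projective as a module, and let $b\in\mC$ be an even unit. Assume that
\begin{equation}\label{boundary}
\val b>0\text{ at all points with }\val t=-\varepsilon,\qquad\val b<0\text{ at all points with }\val t=\varepsilon.
\end{equation}
Adjoin $\tau$ with $\tau^2=0$. Let $\str_\tau$ be the supertrace of $\mC[\tau]$ over $R[\tau]$ for the perturbed structure map $\phi(t)\mapsto\phi(t(1-\tau b))$. We write $[\tau]$ for the coefficient of $\tau$.

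\begin{lemma}\label{onevariable}
\begin{enumerate}
\item $\overline\mC=\mC/(1-b)$ is finite and projective over $\Bbbk$.
\item If $\vartheta:\mC\to R$ is a Frobenius form, then $a\mapsto\sum_{d\in\Z}\CT\vartheta(ab^d)$ is a Frobenius form on $\overline\mC$.
\item $\sum_{d\in\Z}\CT\,[\tau]\str_\tau(ab^d)=\str_{\overline\mC}(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ordinary determinant of $1-b$ is invertible on both boundary circles. By Weierstrass preparation it is a unit times a monic polynomial $p\in\Bbbk[t]$ with $R/p=\Bbbk[t]/p$. So $\overline\mC$ is finite. It is flat because $1-b$ stays injective modulo each maximal ideal of $\Bbbk$. This is (1).

For $\phi\in R[p^{-1}]$, let $\Res\phi$ be its constant term on the circle $\val t=-\varepsilon$ minus its constant term on the other circle. This is the sum of the residues of $\phi\,dt/t$ at the roots of $p$. By \eqref{boundary}, every $R$-linear $\ell:\mC\to R$ satisfies
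\[
\sum_{d\in\Z}\CT\ell(ab^d)=\Res\ell\big(a(1-b)^{-1}\big).
\]
The residue identifies $\op{Hom}_R(\overline\mC,p^{-1}R/R)$ with $\op{Hom}_\Bbbk(\overline\mC,\Bbbk)$. The map $a\mapsto\vartheta(a(1-b)^{-1}\,\cdot\,)$ identifies $\overline\mC$ with the first of these modules. This is (2).

For (3) we may take $a$ even. Choose an even connection $\nabla$ on the module $\mC$, along $t\,d/dt$, and write $a'=[\nabla,a]$. The operator $1-\tau b\nabla$ is an isomorphism from the usual $R[\tau]$-module $\mC[\tau]$ to the perturbed one. It conjugates $a$ to $a+\tau ba'$. Hence $[\tau]\str_\tau(a)=\str(ba')$, which has the same constant term as $-\str(ab')$. The sum in (3) is therefore
\[
\Res\str(a\,\psi^{-1}\psi'),\qquad\psi=1-b .
\]
What remains is a form of the logarithmic residue theorem of Gohberg and Sigal. The displayed expression makes sense for any two-term resolution $\psi$ of $\overline\mC$ by finite projective $R$-modules with connections, and for any lift of $a$ to it. Changing the connections or the lift changes the supertrace by an element of $R$, which has no residue. By Schanuel's lemma, the expression does not depend on the resolution either. Take the resolution $\psi=t\otimes1-1\otimes t$ on $R\otimes_\Bbbk\overline\mC$. Then $\psi'=t\otimes 1$, and the residue is $\str_{\overline\mC}(a)$.
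\end{proof}

\subsection{The Algebra $A$}

\begin{notation}\label{defD}
Fix a basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$, with dual coordinates $t_j$ on $T$. Put $b_j=b_{\lambda_j}$ and $\partial_j=\partial_{\lambda_j}$. Adjoin $\tau_1,\dots,\tau_r$ with $\tau_j^2=0$. Let $\str_\tau$ be the supertrace of $\mA[\tau]$ over $\mR[\tau]$ for the structure map
\begin{equation}\label{perturbed}
t_j\mapsto t_j(1-\tau_jb_j),
\end{equation}
extended by Taylor's formula. Put $D(a)=[\tau_1\cdots\tau_r]\str_\tau(a)$. This is a differential operator $\mA\to\mR$.
\end{notation}

\begin{proposition}\label{algebraA}
For large $q$, independently of the $V_j$, the algebra $A$ is free of finite rank over $\K[[s]]$, the series $\theta$ converges to a Frobenius form on $A$, and
\[
\sum_{\lambda\in\Lambda}\CT D(ab_\lambda)=\str_A(a).
\]
\end{proposition}

\begin{proof}
We work modulo a power of $(s)$, so that the even parts of our algebras are affinoid. At a point of $\mA$ with $\val t=y$ we have
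\begin{equation}\label{valb}
\val b_\lambda=-qh(\lambda,y)+O(|\lambda|).
\end{equation}
The implied constant involves the spectral radii of the $S_{\pm\lambda_j}$ at $s=0$, and does not depend on $q$. Constant terms can be estimated on any torus $\val t=y$ with $y\in\Pi$. Taking $y=-\varepsilon_0\lambda/|\lambda|$ shows that both series converge for large $q$.

Write $y=\sum y_j\lambda_j$. On the subspace where $h(\lambda_i,y)=0$ for all $i<j$, the function $h(\lambda_j,y)$ is a positive multiple of $y_j$ plus a combination of $y_{j+1},\dots,y_r$, because $h$ is positive definite. Choose a box $\{|y_j|\le\varepsilon_j\}\subset\Pi$ with $\varepsilon_1\gg\dots\gg\varepsilon_r$. Then, on that subspace, $h(\lambda_j,y)$ has the sign of $y_j$ along the faces $y_j=\pm\varepsilon_j$. By \eqref{valb} and compactness, if $q$ is large then $b_j$ satisfies \eqref{boundary} for the variable $t_j$ at all points over the box where $b_1=\dots=b_{j-1}=1$. Also, all solutions of the Bethe equations lie over the box, so replacing $\Pi$ by the box does not change $A$.

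Let $\mA_j=\mA/(b_1-1,\dots,b_j-1)$, and let $\mR_j$ be the ring of functions of $t_{j+1},\dots,t_r$. By Lemma~\ref{onevariable} and induction, $\mA_j$ is a finite projective Frobenius algebra over $\mR_j$. The form on $\mA_r=A$ is $\theta$.

For the last formula, let $\str^j$ be the supertrace of $\mA_j[\tau_{>j}]$ over $\mR_j[\tau_{>j}]$, with $t_{j+1},\dots,t_r$ perturbed as in \eqref{perturbed}. Apply Lemma~\ref{onevariable}(3) with $\Bbbk=\mR_j[\tau_{>j}]$, acting on $\mC=\mA_{j-1}[\tau_{>j}]$ in the perturbed way. It gives
\[
\sum_d\CT_{t_j}[\tau_j]\str^{j-1}(ab_j^d)=\str^j(a).
\]
Now compose these identities for $j=1,\dots,r$.
\end{proof}

\begin{proposition}\label{hessian}
Let $x:A\to\K[[s]]$ be a point at whose reduction modulo $s$ the algebra $\mA$ is \'etale over $\mR$. Then $H_A(x)$ is the value at $x$ of $\det(k-\partial\log S)/\vartheta_x$.
\end{proposition}

\begin{proof}
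Integration by parts gives $D=D_0+\sum_j\partial_j\circ D_j$, with a unique $\mR$-linear $D_0$. Write $D_0(a)=\vartheta(ab_1\cdots b_rH_0)$. By Proposition~\ref{algebraA}, $H_0$ maps to $H_A$.

We may compute $D_0$ after completing at $x$, where $\mA$ becomes $\mR$. There $\str_\tau(a)$ is the composite of $a$ with the inverse of the substitution \eqref{perturbed}. Modulo total derivatives, this is $a$ times the logarithmic Jacobian $\det(1-(\tau_j\partial_ib_j)_{ij})$. Hence $D_0(a)=a\det(-\partial_ib_j)$, and $\vartheta_xH_0=\det(-\partial_i\log b_j)$.
\end{proof}

\subsection{The Algebra $\mV$}

The hypothesis on $\pi_1G$ enters through the following facts. Centralizers of semisimple elements in $G$ and in its Levi subgroups are connected, and $W$ acts freely on $\{\delta\ne0\}\subset T$ \cite{St}. Also,
\begin{equation}\label{kunneth}
K_T(X)=R(T)\otimes_{R(G)}K_G(X),
\end{equation}
in both algebraic \cite{Mer} and topological \cite{McL} K-theory.

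Let $\F$ be the fraction field of $\K[[s]]$. Write $A\otimes\F=A_{reg}\times A_{sing}$, where $\delta$ is invertible in the first factor and nilpotent in the second.

\begin{proposition}\label{algebraV}
$(\mV,\theta_G)$ is a Frobenius superalgebra, free of finite rank over $\K[[s]]$. Its formation commutes with setting some of the $s_j$ to zero. On the direct factor $A_{reg}^W$ of $\mV\otimes\F$ we have $H=H_A/\delta$.
\end{proposition}

\begin{proof}
Choose a character $\rho'$ which pairs to $1$ with every simple coroot. Then $\Delta=t^{-\rho'}\Delta_+$ is anti-invariant, and $\delta/\Delta^2$ is an invariant unit. An anti-invariant function vanishes on each hypersurface $t^\alpha=1$, so it is divisible by $\Delta$. By \eqref{kunneth}, the anti-invariant part of $\mA$ is $\Delta\mA^W$. Hence the anti-invariant part of $A$ is $A^-=\Delta A^W$.

Since $\theta$ is $W$-invariant, it gives a perfect pairing on the summand $A^-$. So an element of $A^W$ killed by $\delta$ is killed by $\Delta$, and multiplication by $\Delta$ identifies $\mV$ with $A^-$. This proves the first two claims.

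Because $W$ acts freely, $A_{reg}$ is projective of rank $|W|$ over $A_{reg}^W$. For $a\in A_{reg}^W$ we get $\theta(aH_A)=|W|\,\theta_G(aH)=\theta(a\delta H)$, which proves the last claim.
\end{proof}

\section{Integration over the Jacobian}\label{jacobian}

Here we solve the abelian theory. Let $\Theta\in H^2(J)$ be the class of $k$. It is linear in $k$, and for $k=\mu\otimes\mu$ it is the pullback of the theta class along $\mu:J\to\op{Jac}(\Sigma)$.

\begin{theorem}\label{abelian}
For all $a\in\mA$,
\[
\sum_{d\in\Lambda}\CT\int_Je^\Theta\,\zeta(b_da)=\theta(aH_A^g).
\]
\end{theorem}

\subsection{Reduction to Genus One}

In genus one, define $H_1\in\mA$ by $\int_Je^\Theta\zeta(a)=\vartheta(aH_1)$. In general, degenerate $\Sigma$ to a line which carries $x$ and $g$ elliptic tails. The $T$-bundles of multi-degree zero, trivialized at $x$, form an abelian scheme over the base. On the special fiber they are trivial along the line, and $J$ and $e^\Theta$ split as products over the tails. Lemma~\ref{gluing} gives
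\[
\int_Je^\Theta\zeta(a)=\vartheta(aH_1^g).
\]
So we must show that $H_1$ maps to $H_A$. By Proposition~\ref{algebraA}, it suffices to prove that
\begin{equation}\label{genusone}
\CT\vartheta(ab_1\cdots b_rH_1)=\CT D(a)\qquad\text{for all }a\in\mA.
\end{equation}

Choose a virtual representation $U$ of $T$ with trace form $k$. For any family with total degree $d$, put
\[
Z'=(-1)^{2\rho(d)}\ch\big(\det R\Gamma(C,P(U))^{-1}\big)\cdot Z .
\]
Normalizing a node changes the determinant by the fiber of $\det P(U)$ there. On $(\Pn^1,\mO(\lambda))$ the inverse determinant is $t^{-k(\lambda)}(\det U)^{-1}$. So Lemmas~\ref{gluing} and~\ref{tails}(1,2) hold for $Z'$, with the same product, with $\eta'=\det U\cdot\eta$ in place of $\eta$, and with $b_\lambda$ in place of $S_\lambda$.

By Lemma~\ref{tails}(3), the left side of \eqref{genusone} is the index of $Z'(a)$ over the stack of $T$-bundles of degree $\lambda_1+\dots+\lambda_r$ on an elliptic curve $(\Sigma,x)$. The $T$-invariant part of the index does not depend on the choice of universal bundle. We may therefore compute it on $\Sigma^r$, with the universal bundle $\mO(\sum\lambda_jp_j)$, where $(p_1,\dots,p_r)\in\Sigma^r$.

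\subsection{Chains with Light Points}

For a non-empty finite set $I$, let $L_I$ be the Losev-Manin space \cite{LM}. It is a smooth projective variety. It parametrizes chains of projective lines with two marked ends and with \emph{light} points indexed by $I$. The light points avoid the nodes and the ends but may coincide, and each component carries at least one.

For $I\subset\{1,\dots,r\}$ call the light points $p_j$, and put the bundle $P=\mO(\sum_{j\in I}\lambda_jp_j)$ on the universal chain. This bundle is canonically trivial at the nodes and at the ends. So the Euler characteristic of $Z'$ over $L_I$, with insertions at the two ends, is an $\mR$-bilinear form on $\mA$. We use $\eta'$ to turn it into an operator $\sG_I\in\op{End}_\mR\mA$. Gluing two chains then composes their operators.

Define $\sG_I(a)$ in the same way from $L_{I\sqcup\{x\}}$, inserting $a$ at the extra light point $x$. Thus $\sG_\emptyset(a)$ is multiplication by $a$. With $\tau^I=\prod_{j\in I}\tau_j$, put
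\[
\sG=1+\sum_{I\ne\emptyset}\tau^I\sG_I,\qquad\sG(a)=\sum_I\tau^I\sG_I(a),\qquad\widehat a=\sG(a)\,\sG^{-1}.
\]

\begin{lemma}\label{operators}
For $a,a'\in\mA$,
\begin{enumerate}
\item $\sG(aa')=\sG(a)\,\sG^{-1}\sG(a')$,
\item $\sG(a)-t_j\,\sG(t_j^{-1}a)=\tau_j\,\sG(b_ja)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the forgetful map $L_{I\sqcup\{x,x'\}}\to L_{\{x,x'\}}=\Pn^1$. Blow up the intersection of the sections $x$ and $x'$ in the universal chain, so that they become disjoint, and insert $a$ and $a'$ there. The Euler characteristic of $Z'$ is the same on all fibers.

The fiber where $x=x'$ is $L_{I\sqcup\{x\}}$. Over it the curve has a tail of degree zero carrying both insertions. By Lemma~\ref{tails}(1) it contributes $\sG_I(aa')$.

The fiber where $x$ and $x'$ are separated, in this order, is a reduced divisor with normal crossings. Its branches correspond to the nodes between $x$ and $x'$. Its structure sheaf is the alternating sum, with signs $(-1)^m$, of those of the varieties
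\[
L_{I_0\sqcup\{x\}}\times L_{I_1}\times\dots\times L_{I_m}\times L_{I_{m+1}\sqcup\{x'\}},\qquad I=I_0\sqcup\dots\sqcup I_{m+1}.
\]
Since $\tau_j^2=0$, Lemma~\ref{gluing} gives $\sum_m(-1)^m\sG(a)(\sG-1)^m\sG(a')$.

(2) By \eqref{semilinear}, the coefficient of $\tau^I$ on the left is obtained by multiplying $Z'$ by the class $1-P_x(t_j)^{-1}$. This class vanishes if $j\notin I$. If $j\in I$, it is the class of the divisor $\{p_j=x\}\simeq L_{(I\setminus j)\sqcup\{x\}}$. On this divisor the bundle is the standard one twisted by $\lambda_jx$. The vector field which rotates the chain trivializes the tangent line at $x$. So Lemma~\ref{tails}(2) gives $\sG_{I\setminus j}(b_ja)$.
\end{proof}

\begin{proposition}\label{hat}
$\str(\widehat a)=\str_\tau(a)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{operators}(1), the map $a\mapsto\widehat a$ is multiplicative. The idempotent $\widehat1$ is the identity modulo $\tau$, so it is the identity. We obtain a continuous action of the ring $\mA[\tau]$ on the $\mR[\tau]$-module $\mA[\tau]$. This module is free of rank one over $\mA[\tau]$, because $a\mapsto\widehat a(1)$ is the identity modulo $\tau$.

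Lemma~\ref{operators}(2), with $a=t_j$, says that $t_j(1-\tau_jb_j)$ acts as the scalar $t_j$. By continuity, all scalars in $\mR[\tau]$ act through the structure map \eqref{perturbed}. So $\widehat a$ is multiplication by $a$ on $\mA[\tau]$ with its perturbed module structure.
\end{proof}

\subsection{Genus One}

Take a general pencil of plane cubics, with a base point as the section $x$. Let $Y\to\Pn^1$ be the pullback from $\Mbar_{1,1}$ of Hassett's space \cite{Has} of genus one curves with light points $x,p_1,\dots,p_r$. Then $Y$ is smooth and projective, its general fiber is $\Sigma^r$, and its universal curve carries the bundle $\mO(\sum\lambda_jp_j)$.

Over a nodal cubic the curves are cycles of rational curves. The fiber of $Y$ is a reduced divisor with normal crossings, whose branches correspond to the nodes of the cycle. These are ordered, starting from $x$, once we order the two branches of the cubic at its node. The structure sheaf of this fiber is thus the alternating sum of the direct images of those of
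\[
L_{I_0\sqcup\{x\}}\times L_{I_1}\times\dots\times L_{I_m},\qquad\{1,\dots,r\}=I_0\sqcup\dots\sqcup I_m .
\]
Closing a chain into a cycle takes the supertrace of its operator. Comparing the two fibers, we find
\[
\chi(\Sigma^r,Z'(a))=[\tau_1\cdots\tau_r]\str\big(\sG(a)\,\sG^{-1}\big)=D(a),
\]
by Proposition~\ref{hat}. This proves \eqref{genusone}, and with it Theorem~\ref{abelian}. \qed

\section{The Stack of Parabolic Bundles}\label{parabolic}

Let $\fP$ be the stack of $G$-bundles on $\Sigma$ with a $B$-reduction at $x$. Each character $t^\mu$ defines a line bundle on $\fP$. We prove three properties of the index on $\fP$. The second and third extend arguments which \cite{TW} gives for tautological classes, and the first is what allows us to apply them to $Z$.

\subsection{The Stratification}

Choose a small generic rational parabolic weight $\xi$ in the dominant chamber. We use the following standard description of the Harder-Narasimhan stratification \cite{Tquant,TWpar,TW}.
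\begin{enumerate}
\item[(a)] The strata are smooth and of finite type. They are indexed by Levi subgroups $M\supset T$ and degrees $d\in\pi_1M$ such that the projection $\nu$ of $d+\xi$ to the center of $\op{Lie}M$ has centralizer $M$. The strata with $|\nu|$ below a given bound are finite in number, and their union is open.
\item[(b)] Each stratum retracts to its center $\fZ$, the stack of semistable parabolic $M$-bundles of degree $d$, which has a projective moduli space. These bundles are stable because $\xi$ is generic. The underlying $M$-bundles are semistable because $\xi$ is small. For $M=T$, every $d\in\Lambda$ occurs, and $\fZ=\Bun_T^d(\Sigma)$.
\item[(c)] Let $\mN=\mN_+\oplus\mN_-$ be the part of the tangent complex of $\fP$ along $\fZ$ with non-zero $\nu$-weights. The local cohomology of a perfect complex $F$ along the stratum has a filtration with associated graded
\begin{equation}\label{localcoh}
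R\Gamma\big(\fZ,\ F\otimes\op{Sym}(\mN_+^\vee\oplus\mN_-)\otimes\det\mN_-[-\op{rk}\mN_-]\big).
\end{equation}
The factor multiplying $F$ is an expansion of $1/\lambda_{-1}\mN^\vee$ in perfect complexes of $\nu$-weight $\le0$.
\end{enumerate}

\begin{definition}
A perfect complex $F$ on $\fP$ is \emph{admissible}, with constant $c_F$, if for every point $P$ and every $\lambda:\Cs\to\op{Aut}(P)$ the weights of $\lambda$ on $(F\otimes\mL^{-1})_P$ are at most $(\frac q2\|P\|+c_F)|\lambda|$. An \emph{admissible class} is a locally finite $\C$-linear combination of admissible complexes with a common constant.
\end{definition}

\begin{lemma}\label{finite}
An admissible complex has finite-dimensional cohomology. Only finitely many strata contribute to it, and the set of these is bounded in terms of $c_F$. In particular, an admissible class $F$ has an index $\chi(F)\in\C$.
\end{lemma}

\begin{proof}
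On $\fZ$ we have $\|P\|\le|\nu|+O(1)$, and $\mL$ has $\nu$-weight $-q|\nu|^2+O(|\nu|)$. So $F$ has negative weights when $|\nu|$ is large, and \eqref{localcoh} vanishes. For each remaining stratum, finitely many terms of \eqref{localcoh} have weight zero, and they have finite-dimensional cohomology by (b).
\end{proof}

\subsection{Restriction to $T$-Bundles}

Let $\iota:\Bun_T(\Sigma)\to\fP$ be the natural map. The \emph{abelianization} of an admissible class is
\[
\ab(F)=\frac{\ch\iota^*F}{\ch\lambda_{-1}\mN^\vee}\ \in\ \prod_{d\in\Lambda}\op{Frac}R(T)\otimes H^*(J).
\]
Here $\mN^\vee=\sum_{\alpha>0}(t^\alpha-E_\alpha^\vee-E_{-\alpha}^\vee)$, with $E_\alpha=R\Gamma(\Sigma,P(\alpha))$. By Serre duality, $E_{-\alpha}^\vee$ has the same Chern character as $-E_\alpha-(2g-2)t^\alpha$. So, as in \cite{TW}, we have on Chern characters
\[
\lambda_{-1}(E_\alpha^\vee+E_{-\alpha}^\vee)=(-1)^{\alpha(d)}\,t^{(1-g)\alpha}(\det E_\alpha)^{-1}\big((1-t^\alpha)(1-t^{-\alpha})\big)^{1-g}.
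\]
The determinants shift the level from $qh$ to $k$, and we obtain
\begin{equation}\label{abL}
\ab(\mL)_d=(-1)^{2\rho(d)}\,t^{-k(d)}\,e^\Theta\,\delta^{1-g}\Delta_+^{-1}.
\end{equation}

\begin{proposition}\label{three}
Let $F$ be an admissible class.
\begin{enumerate}
\item If $\ab(F)=0$, then $\chi(F)=0$.
\item If $N>g\dim G$, then $\chi(\delta^NF)=\sum_d\CT\int_J\delta^N\ab(F)_d$.
\item For each $\lambda\in\Lambda$ there is an admissible class $F'$ with $\chi(F')=\chi(F)$ and $\ab(F')_d=\ab(F)_{d+\lambda}$ for all $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first explain how to see that a stratum does not contribute. Let $Z_M$ be the connected center of $M$. Let $\fZ'\to\fZ$ parametrize trivializations of the associated $M/[M,M]$-bundle at $x$. By (b), $\fZ'$ is a smooth proper Deligne-Mumford stack with projective coarse space, and its dimension is at most $g\dim G$. The map $\fZ'\times BZ_M\to\fZ$ is a gerbe with finite band, so \eqref{localcoh} can be computed on $\fZ'\times BZ_M$.

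Let $\fI$ be a component of the inertia stack of $\fZ'$, and let $z\in Z_M$ have finite order. The product of $z$ with the universal automorphism is an automorphism of the parabolic bundles over $\fI$. It has finite order, and its image under $B\to T$ at $x$ is a constant $\gamma\in T$. Decompose $F$ into eigencomplexes $F_\kappa$ for this automorphism, and put
\[
\ch_\gamma F=\sum_\kappa\kappa\ch F_\kappa\in H^*(\fI).
\]
This is multiplicative in $F$. By the Riemann-Roch theorem for Deligne-Mumford stacks \cite{To}, the stratum contributes zero to $\chi(F)$ if $\ch_\gamma F=0$ for all $\fI$ and $z$.

\emph{Proof of (1).} The automorphism reduces the bundles over $\fI$, with their flags, to the centralizer $G_\gamma$, which is connected and reductive. So $\ch_\gamma F$ is pulled back from the analogous class on the stack $\fP_\gamma$ of parabolic $G_\gamma$-bundles. By hypothesis that class vanishes on every $\Bun_T^d(\Sigma)$. It remains to show that
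\[
H^*(\fP_\gamma)\to\prod_dH^*(\Bun_T^d(\Sigma))=\prod_d\C[\mathfrak{t}]\otimes H^*(J)
\]
is injective.

Consider one component of $\fP_\gamma$, and let $c_1,\dots,c_r$ be basic invariant polynomials of $G_\gamma$. By Atiyah \& Bott \cite{AB}, the cohomology is generated over $\C[\mathfrak{t}]$ by the $2gr$ odd K\"unneth components of the classes $c_i(P)$, and by the even classes $\int_\Sigma c_i(P)$ for non-linear $c_i$. The differentials $dc_i$ form a basis of $\mathfrak{t}^*$ over $\C(\mathfrak{t})$. So, over that field, the odd generators restrict to a basis of $H^1(J)$. Modulo nilpotents, the even generators restrict to the derivatives $\partial_dc_i$. These are affine coordinates on the span of the relevant coset of the coroot lattice of $G_\gamma$, and the coset is Zariski dense in its span. Hence the restricted generators satisfy no relation, which proves injectivity.

\emph{Proof of (2).} Let $M\ne T$. If no root of $M$ were trivial on $\gamma$, the centralizer of $\gamma$ in $M$ would be $T$. The parabolic bundles over $\fI$ would then reduce to $T$, contrary to stability. So $\ch_\gamma\delta$ has no constant term, and $\ch_\gamma\delta^N=0$ for reasons of dimension. Only the strata with $M=T$ contribute. For those, $\delta^N\ab(F)_d$ is a Laurent polynomial by \eqref{abL}, so the direction of the expansion in \eqref{localcoh} does not matter.

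\emph{Proof of (3).} The group $\Lambda\rtimes W$ acts on $\Bun_T(\Sigma)$, with $\Lambda$ acting by twisting at $x$. For each $w$ in this group we find an admissible $F^w$ with $\chi(F^w)=\chi(F)$ and $\ab(F^w)=w^*\ab(F)$. It is enough to treat generators, namely the simple affine reflections and the elements which normalize the Iwahori subgroup at $x$. An element of the second kind acts on $\fP$, compatibly with $\iota$, and we take $F^w=w^*F$.

A simple affine reflection $w$ defines a minimal parahoric subgroup, and so a $\Pn^1$-fibration $\pi_w:\fP\to\fP_w$ onto a stack of parahoric bundles. Let $\ell$ be its relative cotangent line, and put
\[
F^w=(1-\ell)\,\pi_w^*R\pi_{w*}F-F .
\]
Since $R\pi_{w*}\ell=\mO[-1]$, we have $\chi(F^w)=\chi(F)$. Over $\Bun_T(\Sigma)$ the two $T$-fixed sections of the fibration are $\iota$ and $\iota\circ w$. Localization on the fibers gives
\[
\iota^*\pi_w^*R\pi_{w*}F=\frac{\iota^*F}{1-\ell}+w^*\Big(\frac{\iota^*F}{1-\ell}\Big).
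\]
The class $\lambda_{-1}\mN^\vee/(1-\ell)$ comes from the tangent complex of $\fP_w$, so it is $w$-invariant. Hence $\ab(F^w)=w^*\ab(F)$.

Finally we check admissibility. In both cases the weights of $F^w$ at $(P,\lambda)$ are bounded, up to $O(|\lambda|)$, by those of $F$ at $\lambda$-equivariant modifications $P'$ of $P$ at $x$ with poles of bounded order. For reflections this is Lemma~\ref{fixedweights}, applied to $\Pn^1$. Such a modification changes $\|P\|$ by $O(1)$, and it changes the weight of $\mL$ by $O(|\lambda|)$.
\end{proof}

\section{The Index Theorem}\label{index}

We now prove the Main Theorem. Choose $q_0\ge2(c^2+c/\varepsilon_0)$ so large that Proposition~\ref{algebraA} holds for $q\ge q_0$. Part (2) is Proposition~\ref{algebraV}.

By Proposition~\ref{weights}, the coefficients of $\mL\otimes Z(a_1,\dots,a_n)$ are admissible on $\fP$, with a constant which is uniform when $e$ is bounded above. Pullback to $\fP$ preserves cohomology, so part (1) follows from Lemma~\ref{finite}. It remains to prove part (3).

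\subsection{The Index as a Functional}

Let $\mA'\subset\mA$ be the $\mR$-span of the algebraic classes from $K_G(X)$. It is a closed submodule, and by \eqref{kunneth} it contains all algebraic $T$-equivariant classes. Quantum products and Seidel elements are defined by algebraic correspondences. So $\mA'$ is a commutative $W$-stable subalgebra containing the $b_\lambda$. Put $A'=\mA'/(b_\lambda-1)$. Since $\mA$ is finite over $\mA'$, the affinoid algebra $A'/(s)$ has finitely many points. Hence $A'$ is finite over $\K[[s]]$.

Write $a\in\mA'$ as a finite sum $\sum\phi_iE_i$, with $\phi_i\in\mR$ and equivariant vector bundles $E_i$. Then
\[
\mL\otimes Z(a)=\sum_i\phi_i\cdot\mL\otimes Z(E_i)
\]
is a series of complexes on $\fP$. We claim that its coefficients are admissible classes. Fix a monomial in $s$. A term $Q^{e'}t^\mu$ of $\phi_i$ has $\varepsilon_0|\mu|\le e'+O(1)$. By Proposition~\ref{weights}(1), it contributes to the coefficient of $Q^e$ at $P$ only if $e'\le e+c\|P\|$. So the sum is locally finite. By Proposition~\ref{weights}(2), if $e$ is bounded above then the weights of $Z(a)$ are at most
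\[
\big((c^2+c/\varepsilon_0)\|P\|+O(1)\big)|\lambda| .
\]
This proves the claim. Let $\Ind(a)\in\K[[s]]$ be the index of $\mL\otimes Z(a)$ on $\fP$.

By Lemma~\ref{tails}(3) and \eqref{abL},
\begin{equation}\label{abZ}
\ab\big(\mL\otimes Z(a)\big)_d=\delta^{1-g}\Delta_+^{-1}\,e^\Theta\,\zeta(b_da).
\end{equation}
Proposition~\ref{three}(1) shows that $\Ind(a)$ depends only on $a$. Parts (1) and (3) of that proposition give $\Ind(b_\lambda a)=\Ind(a)$. So $\Ind$ is a $\K[[s]]$-linear functional on $A'$. Part (2) and Theorem~\ref{abelian} give, for large $N$,
\begin{equation}\label{regular}
\Ind(\delta^Na)=\theta\big(\delta^{N+1-g}\Delta_+^{-1}\,aH_A^g\big).
\end{equation}

The class $\Delta_+$ is the alternating sum of the relative differential forms of $\fP\to\Bun_G(\Sigma)$, so its direct image is $|W|$. Also, by Lemma~\ref{tails}(3), $\mL\otimes Z(a_1,\dots,a_n)$ and $\mL\otimes Z(a_1\cdots a_n)$ have the same abelianization. Therefore
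\begin{equation}\label{reduction}
\langle a_1,\dots,a_n\rangle_g=|W|^{-1}\Ind(\Delta_+a_1\cdots a_n).
\end{equation}

\subsection{Moving Off the Walls}

To combine \eqref{regular} and \eqref{reduction}, we must write $\Delta_+$ as a multiple of $\delta^N$. Let $n_+$ be the number of positive roots, and put $z_\beta=(1-t^\beta)(1-t^{-\beta})$. For $1\le m\le n_+$, let $f_m\in R(G)$ be the elementary symmetric function of degree $n_+-m+1$ in the $z_\beta$, $\beta>0$.

Both sides of the formula in the Main Theorem commute with setting variables to zero, and $q_0$ does not depend on the $V_j$. So we may assume that all the $f_m$ occur among the $V_j$.

\begin{lemma}\label{walls}
In each local factor of the Artinian ring $A'\otimes\F$, the element $\Delta_+$ is either invertible or zero.
\end{lemma}

\begin{proof}
A local factor corresponds to a minimal prime $\mathfrak{p}$ of $A'$. Let $\Phi$ be the set of positive roots $\beta$ with $1-t^\beta\in\mathfrak{p}$. If $\Phi$ is empty, then $\Delta_+$ is invertible. Otherwise pick $\alpha\in\Phi$, and put $b=b_{\alpha^\vee}$.

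The reflection in $\alpha$ sends $b$ to $b^{-1}$, and $\mA'$ is spanned over $\mR$ by invariant classes. Hence
\[
b-b^{-1}=(1-t^\alpha)v\qquad\text{for some }v\in\mA'.
\]
The left side vanishes in $A'$. So it suffices to show that $v\notin\mathfrak{p}$, for then $1-t^\alpha$ vanishes in the local factor.

Let $f=f_{|\Phi|}$, and let $\sigma$ be its variable. Every monomial of $f$ contains some $z_\beta$ with $\beta\in\Phi$. So all first derivatives of $f$ lie in the ideal $\mathfrak{a}=(1-t^\beta:\beta\in\Phi)$. By Remark~\ref{potential}, $\partial/\partial\sigma$ is a derivation of $\mA'$ which sends $b_\lambda$ to $b_\lambda\,\partial_\lambda f$. It therefore descends to $A'/\mathfrak{a}$. In characteristic zero a derivation preserves minimal primes, so it preserves $\mathfrak{p}/\mathfrak{a}$. If $v$ were in $\mathfrak{p}$, then so would be
\[
\frac{\partial v}{\partial\sigma}=(b+b^{-1})\,\frac{\partial_{\alpha^\vee}f}{1-t^\alpha}.
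\]
Modulo $\mathfrak{p}$ we have $b=1$ and $\partial_{\alpha^\vee}(1-t^\alpha)=-2$. So this element is congruent to
\[
-\partial_{\alpha^\vee}^2f\equiv2\sum_{\beta\in\Phi}\beta(\alpha^\vee)^2\cdot\prod_{\beta\notin\Phi}z_\beta ,
\]
which is not in $\mathfrak{p}$.
\end{proof}

\begin{proof}[End of the proof of the Main Theorem]
Put $a=a_1\cdots a_n$, and take $N$ large. By Lemma~\ref{walls}, $\Delta_+a=\delta^Na'$ for some $a'\in A'\otimes\F$. The element $\delta^{N+1-g}\Delta_+^{-1}a'$ maps to $\delta^{1-g}a$ in $A_{reg}$, and to zero in $A_{sing}$. Let $1_{reg}$ be the unit of $A_{reg}$. Then \eqref{regular} and \eqref{reduction} give
\[
\langle a_1,\dots,a_n\rangle_g=|W|^{-1}\theta\big(1_{reg}\,\delta\,a\,(H_A/\delta)^g\big).
\]
The lemma also shows that $\delta$ vanishes in $A_{sing}$, so $\mV\otimes\F=A_{reg}^W$. By Proposition~\ref{algebraV}, the right side is $\theta_G(aH^g)$. Both sides lie in $\K[[s]]$, so they are equal there.
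\end{proof}

\begin{proof}[Proof of the Corollary]
By Hensel's lemma, $A$ is a product of copies of $\K[[s]]$. The element $\delta$ is a unit in $\mV$, since it is one modulo $s$. So the invariant is $\sum_xH(x)^{g-1}\prod a_i(x)$, summed over the stated orbits. Propositions~\ref{algebraV} and~\ref{hessian} compute $H(x)$.
\end{proof}

\subsection{Examples}

\begin{ex}[a point]
Here $\mA=\mR$. At $s=0$ we have $S_\lambda=1$ and $\vartheta=\op{id}$. The Corollary gives $\langle\ \rangle_g=\sum_t(\det k/\delta(t))^{g-1}$, summed over the regular solutions of $t^{k(\lambda)}=(-1)^{2\rho(\lambda)}$ modulo $W$. This is Verlinde's formula. With the twisting of Remark~\ref{potential}, it is the formula of \cite{TW} for even classes.
\end{ex}

\begin{ex}[the projective line]
Let $G=\Cs$, and let $\C_m$ be the representation of weight $m$. Take $V_0=\C_1$, $X=\Pn(\C_0\oplus\C_1)$, $\omega=\mO(1)$ and $s=0$. Let $z$ be the class of the fixed point $\Pn(\C_0)$. Then
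\[
\mA=\mR[z]/\big(z(1-t+tz)-Q\big),\qquad\vartheta(1)=\vartheta(z)=(1-Q)^{-1}.
\]
The bundle $\Pn(\mO\oplus\mO(-1))$ over $\Pn^1$ has one section of degree zero. In positive degrees its stacks of sections are smooth, with rationally connected evaluation fibers. This gives $S_{-1}=z$. The Bethe equation is $z=t^{-q}$, and the Corollary becomes
\[
\langle\ \rangle_g=\sum_{p(t)=0}\big((1-Qt^q)\,p'(t)\big)^{g-1},\qquad p(t)=Qt^q+t-1-t^{1-q}.
\]
For $g=0,1,2$ this equals $(1-Q)^{-1}$, $\ 2q-1$, and $2q^2-1-(2q-1)^2Q$.
\end{ex}

\section{Towards Nodal Curves}\label{further}

The program of \cite{FTT} asks for classes in the K-theory of $\Mbar_{g,n}$. The numbers computed here are the indices on the fibers over smooth curves, and so would be the ranks of those classes. The classes themselves require a completion of the stack of bundles over nodal curves, as in \cite{FTT,Sol,HLH2}. Our proof avoids such a completion by degenerating only $T$-bundles, and we do not prove a gluing law for the classes.

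Two hypotheses also remain. The bound on the level is used to dominate the weights of the obstruction spaces, which grow with the instability of the bundle. We have not tried to find the best bound. The hypothesis on $\pi_1G$ is used to make centralizers connected. Without it, bundles which do not reduce to $T$ can contribute, already when $X$ is a point.

\begin{thebibliography}{99}\small

\bibitem{AHR} J.~Alper, J.~Hall, D.~Rydh, A Luna \'etale slice theorem for algebraic stacks, Ann. of Math. 191 (2020).

\bibitem{AB} M.~Atiyah, R.~Bott, The Yang-Mills equations over Riemann surfaces, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem{Beh} K.~Behrend, Gromov-Witten invariants in algebraic geometry, Invent. Math. 127 (1997).

\bibitem{BZ} F.~Benini, A.~Zaffaroni, Supersymmetric partition functions on Riemann surfaces, arXiv:1605.06120.

\bibitem{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

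\bibitem{CK} C.~Closset, H.~Kim, Comments on twisted indices in 3d supersymmetric gauge theories, arXiv:1605.06531.

\bibitem{FTT} E.~Frenkel, C.~Teleman, A.~J.~Tolland, Gromov-Witten gauge theory, Adv. Math. 288 (2016), arXiv:0904.4834.

\bibitem{Giv} A.~Givental, On the WDVV equation in quantum K-theory, Michigan Math. J. 48 (2000).

\bibitem{Gon} E.~Gonz\'alez, Quantum Kirwan and shift operators, arXiv:2612.20245.

\bibitem{GW} E.~Gonz\'alez, C.~Woodward, Quantum Kirwan for quantum K-theory, arXiv:1911.03520.

\bibitem{HL} D.~Halpern-Leistner, Derived $\Theta$-stratifications and the D-equivalence conjecture, arXiv:2010.01127.

\bibitem{HLH} D.~Halpern-Leistner, A.~Fernandez Herrero, The structure of the moduli of gauged maps from a smooth curve, arXiv:2305.09632.

\bibitem{HLH2} D.~Halpern-Leistner, A.~Fernandez Herrero, Quantum operations on the ring of symmetric functions, preprint.

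\bibitem{Has} B.~Hassett, Moduli spaces of weighted pointed stable curves, Adv. Math. 173 (2003).

\bibitem{Khan} A.~Khan, K-theory and G-theory of derived algebraic stacks, Jpn. J. Math. 17 (2022).

\bibitem{Lee} Y.-P.~Lee, Quantum K-theory I: Foundations, Duke Math. J. 121 (2004).

\bibitem{LM} A.~Losev, Yu.~Manin, New moduli spaces of pointed curves and pencils of flat connections, Michigan Math. J. 48 (2000).

\bibitem{MR} E.~Mann, M.~Robalo, Brane actions, categorifications of Gromov-Witten theory and quantum K-theory, Geom. Topol. 22 (2018).

\bibitem{McL} J.~McLeod, The K\"unneth formula in equivariant K-theory, Lecture Notes in Math. 741, Springer, 1979.

\bibitem{Mer} A.~Merkurjev, Comparison of the equivariant and the standard K-theory of algebraic varieties, St. Petersburg Math. J. 9 (1998).

\bibitem{NS} N.~Nekrasov, S.~Shatashvili, Bethe/gauge correspondence on curved spaces, J. High Energy Phys. (2015).

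\bibitem{PT} D.~Pomerleano, C.~Teleman, Quantization commutes with reduction again: the quantum GIT conjecture I, preprint, 2024.

\bibitem{Sei} P.~Seidel, $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings, Geom. Funct. Anal. 7 (1997).

\bibitem{Sol} P.~Solis, A complete degeneration of the moduli of $G$-bundles on a curve, arXiv:1311.6847.

\bibitem{St} R.~Steinberg, Torsion in reductive groups, Adv. Math. 15 (1975).

\bibitem{Tquant} C.~Teleman, The quantization conjecture revisited, Ann. of Math. 152 (2000).

\bibitem{Tseattle} C.~Teleman, Loop groups and $G$-bundles on curves, lecture, Seattle, 2005.

\bibitem{Ticm} C.~Teleman, Gauge theory and mirror symmetry, arXiv:1404.6305.

\bibitem{TWpar} C.~Teleman, C.~Woodward, Parabolic bundles, products of conjugacy classes and Gromov-Witten invariants, Ann. Inst. Fourier 53 (2003).

\bibitem{TW} C.~Teleman, C.~Woodward, The index formula for the moduli of $G$-bundles on a curve, Ann. of Math. 170 (2009).

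\bibitem{To} B.~To\"en, Th\'eor\`emes de Riemann-Roch pour les champs de Deligne-Mumford, K-Theory 18 (1999).

\end{thebibliography}

\end{document}
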